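\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Eq}{\mathsf{Eq}}
\newcommand{\Pos}{\mathsf{Pos}}
\newcommand{\Run}{\mathsf{Run}}
\newcommand{\Bl}{\mathsf{Bl}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{\bf Subgroups of Groups with Quadratic Dehn Function and the Complexity of the Word Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}

We prove that a finitely generated group whose word problem is accepted in nondeterministic time $T(n)$, with $T$ superadditive, embeds quasi-isometrically and with the Congruence Extension Property into a finitely presented group with Dehn function at most $T(n)^2$. In particular, linear time gives a quadratic Dehn function. The Grigorchuk group and all finitely generated linear groups over number fields also embed in this way into groups with quadratic Dehn function. Finally, for every $\alpha\geq2$, a finitely generated group embeds into a finitely presented group with Dehn function at most $n^{\alpha+o(1)}$ if and only if its word problem is accepted by a one-tape nondeterministic Turing machine in time $n^{\alpha+o(1)}$.

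\section{Introduction}

Let $\cP$ be a finite presentation of a group $H$. The \textit{area} of a word that is trivial in $H$ is the least number of conjugates of relators and their inverses whose product is freely equal to it. The \textit{Dehn function} $\delta_H(n)$ is the largest area of a trivial word of length at most $n$. We write $f\preccurlyeq g$ if $f(n)\leq Cg(Cn)+Cn+C$ for some constant $C$. Up to the resulting equivalence, $\delta_H$ depends only on $H$. Hyperbolic groups have linear Dehn function, and every other finitely presented group satisfies $n^2\preccurlyeq\delta_H$ [6], [12].

Subgroups of hyperbolic groups are severely restricted. For instance, they are never infinite torsion groups [4]. Wagner [18] showed that this restriction disappears at the next level. If $q\geq2^{48}$ is odd or divisible by $2^9$, then the free Burnside group $B(m,q)$ embeds into a finitely presented group with quadratic Dehn function. This raises the question:

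\begin{center}
Which finitely generated groups embed into groups with a given bound on the Dehn function?
\end{center}

The known general answers are quantitative forms of Higman's theorem [8]. Suppose the word problem of $G$ is accepted by a multi-tape nondeterministic Turing machine in time $T(n)\geq n$. Under superadditivity assumptions, Birget, Ol'shanskii, Rips, and Sapir [1] embedded $G$ into a group with Dehn function at most $n^2T(n^2)^4$. Chornomaz and Wagner [2] lowered this to $n^2T(n^2)^{2+\eps}$. They conjectured that $T(n)^{2+\eps}$ is attainable whenever $T^2$ is superadditive (Conjecture 2.3 of [2]). The best general bound known to us is $n^4+T(n)^{2+\eps}$ for superadditive $T$, due to Wagner [19]. A quasi-optimal refinement is announced in [19], with the caveat that it will not produce quadratic Dehn functions in general.

We remove both the term $n^4$ and the $\eps$. Call a function $f$ \textit{admissible} if $f(n)\geq n^2$ and $f(n)/n^{1+\eta}$ is nondecreasing for some $\eta>0$. A subgroup $G\leq H$ has the \textit{Congruence Extension Property} (CEP) if every epimorphism $G\to G_1$ extends to a homomorphism from $H$ to a group containing $G_1$. Call $G$ \textit{$f$-embeddable} if it has a bi-Lipschitz CEP-embedding into a finitely presented group $H$ with $\delta_H\preccurlyeq f$. The groups $H$ that we construct contain $\mathbb Z^2$, so for $f(n)=n^2$ their Dehn function is exactly quadratic.

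\begin{theorem}\label{main}
Let $G$ be a finitely generated group whose word problem is accepted by a multi-tape nondeterministic Turing machine in time $T(n)$. Then $G$ is $f$-embeddable for every admissible $f\geq T^2$. In particular, if the word problem is accepted in nondeterministic linear time, then $G$ embeds into a finitely presented group with quadratic Dehn function.
\end{theorem}

If $T$ is superadditive, take $f(n)=n^2\max_{m\leq n}T(m)^2/m^2\leq4T(n)^2$. If only $T^2$ is superadditive, take $f(n)=n^{1+\eps}\max_{m\leq n}T(m)^2/m^{1+\eps}\leq2T(n)^{2+\eps}$. The latter proves the conjecture of [2].

Theorem \ref{main} is the case of the following statement in which $R$ consists of all trivial words. Its hypothesis is a mass condition of the kind introduced in [18] and [19].

\begin{theorem}\label{mass}
Let $G=\gen{X\mid R}$ with $X$ finite, and let $R$ be accepted by a multi-tape nondeterministic Turing machine. For $r\in R$, let $\tau(r)$ be $1+|r|$ plus the length of a shortest run accepting $r$. Let $f$ be admissible. Suppose that, for some $C$, every nonempty word $w$ that is trivial in $G$ is a product of conjugates of words $r_i^{\pm1}$, $r_i\in R$, with $\sum\tau(r_i)^2\leq Cf(C|w|)$. Then $G$ is $f$-embeddable.
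\end{theorem}

For $R=\{u^q\}$, the estimate of Section 2.9 of [18] is this hypothesis with $f(n)=n^2$. So Theorem \ref{mass} contains the three main theorems of [18]. The method also applies to groups for which the usual algorithms take more than linear time.

\begin{theorem}\label{examples}
The first Grigorchuk group and every finitely generated linear group over a number field are $n^2$-embeddable.
\end{theorem}

Finally, we show that the complexity measure which governs these embeddings is time on a \textit{single} tape.

\begin{theorem}\label{onetape}
Let $G$ be a finitely generated group and let $T$ be admissible.
\begin{enumerate}
\item If the word problem of $G$ is accepted by a one-tape nondeterministic Turing machine in time $T(n)$, then $G$ is $f$-embeddable for $f(n)=T(n)\,2^{C\sqrt{\log T(n)}}$ and some $C$.
\item If $G$ is a subgroup of a finitely presented group $H$ with $\delta_H\preccurlyeq T$, then the word problem of $G$ is accepted by a one-tape nondeterministic Turing machine in time $CT(Cn)\log^CT(Cn)$ for some $C$.
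\end{enumerate}
\end{theorem}

Any bound $T(n)\leq n^{\alpha+o(1)}$ with $\alpha\geq2$ is dominated by the admissible bound $n^2\max_{m\leq n}(1+T(m)/m^2)$, which has the same form. So the question above has the following answer at the level of exponents.

\begin{corollary}
Let $\alpha\geq2$. A finitely generated group embeds into a finitely presented group with Dehn function at most $n^{\alpha+o(1)}$ if and only if its word problem is accepted by a one-tape nondeterministic Turing machine in time $n^{\alpha+o(1)}$.
\end{corollary}

We do not know whether the subpolynomial factors in Theorem \ref{onetape} can be removed. In particular, we do not obtain an exact description of the subgroups of groups whose Dehn function is precisely quadratic.

The proofs have two independent parts. In Sections 2--4, we embed groups whose relations form finitely many \textit{patterns} in a variable group word. The ambient group is a circle of twelve sectors of a very small $S$-machine. The ideas of $S$-machines, locked sectors, and two machines differing in one special sector come from [16], [1], [14], [13], and [18], and ultimately from Higman's rope trick [8]. The machine used here never simulates a Turing machine, which makes it possible to estimate areas by Bass--Serre theory and Gromov's dyadic subdivision ([7], see also [3]).

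The computation is instead carried out in Section 5 by a small cancellation group. Certain words in this group become trivial exactly when the statements they encode are derivable in a given proof system, of a kind resembling Smullyan's elementary formal systems [17]. Each level of a derivation multiplies the area by a constant. This loss is harmless when statements are split into sufficiently many shorter ones. Sections 6--8 supply proof systems for the four theorems.

\section{Amalgams and ladders}

\subsection{Conventions} \

Fix an admissible function $f$. Each finitely generated group carries a fixed finite generating set, and $|g|$ denotes word length. Constants in $O(\cdot)$ may depend on the groups and machines at hand, but never on the words considered. We write $f^*(n)$ for any quantity bounded by $Cf(Cn)$ with such a constant $C$. Since $f$ is superadditive, $\sum f^*(n_i)=f^*(\sum n_i)$.

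In Sections 2--4, areas are taken with respect to one finite presentation $\cP$, specified in Section 4.1. A group whose generators are among those of $\cP$ is called \textit{filled} if each of its trivial words of length $n$ has area $f^*(n)$.

\subsection{Normal forms} \

Let $\Lambda=\Lambda_1*_{E_1}\Lambda_2*_{E_2}\dots*_{E_{p-1}}\Lambda_p$, with all $\Lambda_i$ and $E_i$ finitely generated. The generators of $E_i$ are included among those of both adjacent vertex groups. The Bass--Serre tree has vertices $g\Lambda_i$ and edges $gE_i$.

A \textit{normal form} of $g$ from $\Lambda_a$ to $g\Lambda_b$ is a factorization $g=x_0\cdots x_q$ with $x_i\in\Lambda_{\nu_i}$ such that the vertices $x_0\cdots x_{i-1}\Lambda_{\nu_i}$ are the consecutive vertices of the geodesic from $\Lambda_a$ to $g\Lambda_b$. Its \textit{size} is $\sum(1+|x_i|)$, where $x_i$ is measured in $\Lambda_{\nu_i}$.

\begin{lemma}\label{normal}
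Suppose the edge groups are undistorted in $\Lambda$. Then for all $a,b$, every $g$ has a normal form from $\Lambda_a$ to $g\Lambda_b$ of size $O(1+|g|)$. In particular, the vertex groups are undistorted.
\end{lemma}

\begin{proof}
A shortest word for $g$ traces a path of length $O(1+|g|)$ from $\Lambda_a$ to $g\Lambda_b$. Cut the word at the last crossing of each edge of the geodesic. Each piece consists of letters of one vertex group and of subwords read during excursions from the corresponding vertex. An excursion leaves and returns along the same edge, so its subword represents an element of an edge group. It can therefore be rewritten in the generators of that edge group with only a linear increase in length.
\end{proof}

Two normal forms that run along the same part of a geodesic give a \textit{ladder}. This is a sequence of relations
$$x_i^{-1}l_{i-1}x_i'=l_i\qquad(1\leq i\leq q),$$
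called \textit{cells}, each holding in a vertex group. The \textit{rungs} $l_{i-1}$ and $l_i$ lie in the edge groups through which the geodesic enters and leaves that vertex. If these are the same edge group, then $x_i$ does not belong to it, and the cell is a \textit{reflection}. Otherwise the cell is \textit{straight}. The \textit{size} of the ladder is $\sum(1+|x_i|+|x_i'|)$. Its \textit{area} is that of the word $(x_1\cdots x_q)^{-1}l_0x_1'\cdots x_q'l_q^{-1}$.

\begin{lemma}\label{criterion}
Suppose the edge groups are undistorted in $\Lambda$ and the vertex groups are filled. Suppose also that every ladder whose size and rung lengths are at most $n$ has area $f^*(n)$. Then $\Lambda$ is filled.
\end{lemma}

\begin{proof}
For each $g$, fix a normal form $\omega(g)$ from $\Lambda_1$ to $g\Lambda_1$ as in Lemma \ref{normal}. Let $|g|,|g'|\leq n$. The three geodesics of the triangle $\omega(g)\omega(g')\omega(gg')^{-1}$ form a tripod. Each leg gives a ladder of size $O(n)$, whose rungs have length $O(n)$ by undistortion. What remains at the three tips and at the center are relations of length $O(n)$ in vertex groups. So the triangle has area $f^*(n)$.

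Now pad a trivial word with trivial letters so that its length is $2^k$. For all $i,j$, join its vertices at positions $i2^j$ and $(i+1)2^j$ by a normal form. This cuts it into $2^k$ bounded loops and, for each $1\leq j\leq k$, into $2^{k-j}$ triangles of area $f^*(2^j)$. Finally, $2^{k-j}f(C2^j)\leq2^{-\eta(k-j)}f(C2^k)$, so the total area is $f^*(2^k)$.
\end{proof}

\section{Pattern presentations and sectors}

\subsection{Pattern presentations} \

Let $\Gamma$ be a finitely generated group. Let $E\leq\Gamma$ be a free subgroup of finite rank at least two, whose basis is part of the generating set of $\Gamma$. A \textit{pattern} is an expression
$$U(u)=g_0\varphi_1(u)g_1\cdots\varphi_p(u)g_p,$$
where $u$ ranges over a finitely generated free group $F$, the $g_i$ are fixed words, and the $\varphi_i:F\to E$ are homomorphisms. A \textit{pattern presentation} of $\Gamma$ consists of finitely many families of relations $U(u)=U'(u)$, $u\in F$. The \textit{weight} of such a relation is $(1+|u|)^2$.

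\begin{theorem}\label{pattern}
Suppose $\Gamma$ has a pattern presentation such that:
\begin{enumerate}[label=(E\arabic*)]
\item $E$ is undistorted in $\Gamma$;
\item if $gvg'=v'$ with $v,v'\in E$ and $g\notin E$, then $|v|=O(|g|+|g'|)$;
\item every trivial word of length $n$ is a product of conjugates of relators and their inverses of total weight $f^*(n)$.
\end{enumerate}
Then $\Gamma$ is $f$-embeddable.
\end{theorem}

The proof occupies this section and the next. We first normalize the presentation.

A pattern is freely equal to $\psi_1(u)\cdots\psi_p(u)U(1)$, where each $\psi_i$ is the conjugate of $\varphi_i$ by a fixed word. So a family may be replaced with the relation $U(1)=U'(1)$ and a family that equates two products of homomorphisms. Several such families can be merged into one: take the free product of their groups $F$, extend each homomorphism trivially to the other factors, and multiply the equations. Thus $\Gamma$ is defined by a finite set $R_0$ of relations and one family
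\begin{equation}\label{family}
\psi_1(u)\cdots\psi_s(u)=\psi_1'(u)\cdots\psi_s'(u),\qquad u\in F,
\end{equation}
and (E3) still holds.

Fix an injective homomorphism $\iota:F\to E$. Multiply both sides of \eqref{family} by $\iota(u)$ on the left and on the right, and insert trivial homomorphisms. In this way we arrange that $s\geq6$ and
\begin{equation}\label{guard}
\psi_2=\psi_{s-1}'=\iota,\qquad\psi_1=\psi_1'=\psi_2'=\psi_{s-1}=\psi_s=\psi_s'=1.
\end{equation}

\subsection{Sectors} \

Let $A=A_1*\dots*A_s$, where $A_j=\{u_j:u\in F\}$ is a copy of $F$. The letters of $A_j$ have \textit{phase} $j$. Phases $1$ and $s$ are \textit{extreme}, and the others are \textit{middle}. Put $\sigma(u)=u_1u_2\cdots u_s$, and let $\Sigma\leq A$ be generated by all $\sigma(u)$.

A \textit{sector} is a group
$$W=\gen{B,A\mid[A_j,B_j]=1,\ 1\leq j\leq s},$$
where $B_1,\dots,B_s$ are subgroups of a \textit{tape group} $B$, together with homomorphisms $\hat\lambda,\hat\mu:A_j\to B_j$ for each $j$. Its \textit{sides} are the homomorphisms $\lambda,\mu:A\to W$ given by $\lambda(a)=\hat\lambda(a)a$ and $\mu(a)=\hat\mu(a)a$ for $a\in A_j$.

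The retraction $\rho:W\to A$ that kills $B$ is a left inverse of both sides. The group $B$ is also a retract of $W$. We generate $W$ by the generators of $B$, the letters $\theta$ of $A$, and the elements $\lambda(\theta)$ and $\mu(\theta)$. Three sectors are used.

\begin{itemize}
\item The sector $V$ has $B=Y_1*\dots*Y_{s-1}$, where $Y_j=\{u^{(j)}:u\in F\}$ is a copy of $F$. With $Y_0=Y_s=1$, set $B_j=Y_{j-1}*Y_j$, $\hat\lambda(u_j)=u^{(j)}$, and $\hat\mu(u_j)=u^{(j-1)}$.
\item The sector $S$ has $B=\Gamma$, with $B_j=\Gamma$ for middle $j$ and $B_1=B_s=1$. Set $\hat\lambda(u_j)=\psi_j(u)$ and $\hat\mu(u_j)=\psi_j'(u)$.
\item The sector $S_0$ has $B=E$, with $B_j=E$ for middle $j$ and $B_1=B_s=1$. Set $\hat\lambda(u_2)=\hat\mu(u_{s-1})=\iota(u)$, and let all other values be trivial.
\end{itemize}

The sectors $S$ and $S_0$ are called \textit{guards}. In all three sectors,
\begin{equation}\label{sweep}
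\lambda(\sigma(u))=\mu(\sigma(u)).
\end{equation}
In $V$, both sides equal $u_1u^{(1)}u_2u^{(2)}\cdots u^{(s-1)}u_s$. In $S_0$, both equal $u_1\iota(u)u_2\cdots u_s$. In $S$, the commutation relations turn \eqref{sweep} into \eqref{family}. Each of these transformations uses $O(|u|^2)$ commutations.

\subsection{Computations} \

Let $\alpha,\beta\in\{\lambda,\mu\}$ and let $m$ be a nonempty reduced word in $A$. An \textit{$(\alpha,\beta)$-computation} with \textit{history} $m$ assigns a \textit{tape} $t(p)\in B$ to each prefix $p$ of $m$. We require that whenever $p\theta$ is a prefix and the letter $\theta$ has phase $j$,
$$t(p)\in B_j\qquad\text{and}\qquad t(p\theta)=\hat\alpha(\theta)^{-1}t(p)\hat\beta(\theta).$$
The computation is \textit{straight} if $\alpha\neq\beta$. It is a \textit{reflection} if $\alpha=\beta$ and the tapes are nontrivial. Inverting all tapes turns a $(\mu,\lambda)$-computation into a $(\lambda,\mu)$-computation.

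\begin{lemma}\label{cell}
Suppose $x^{-1}\alpha(l)x'=\beta(l')$ in a sector, with $l,l'\in A$. Let $l=bmb'$ be a reduced factorization with $m\neq1$, $|b|\geq|x|$, and $|b'|\geq|x'|$. Then
$$t(p)=\alpha(bp)^{-1}\,x\,\beta(\rho(x)^{-1}bp)$$
is an $(\alpha,\beta)$-computation with history $m$, and $|t(1)|=O(|b|)$, $|t(m)|=O(|b'|)$. If $\alpha=\beta$ and $x\notin\alpha(A)$, then it is a reflection.
\end{lemma}

\begin{proof}
The sector is a multiple HNN-extension of $B$, and $\rho$ maps its Bass--Serre tree onto the Cayley tree of $A$. The words $\alpha(l)$, $x'$, $\beta(l')^{-1}$, $x^{-1}$ trace a closed path in the Bass--Serre tree. The first and third of them project injectively to the Cayley tree. The projections of the other two contain no edge of the segment $[b,bm]$.

So each edge of $\alpha(l)$ over this segment is also the edge of $\beta(l')$ over the same place. Edge stabilizers for letters of phase $j$ are conjugates of $B_j$, so this says that $t(p),t(p\theta)\in B_j$. The recurrence follows because $\theta$ centralizes $B_j$.

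The bounds follow from the formula for $t(1)$, from $t(m)=\alpha(b')x'\beta(b'\rho(x'))^{-1}$, and from the retraction onto $B$. The last assertion is clear from the formula for $t(p)$.
\end{proof}

The following terms refer to a parameter $h\geq1$. A word is \textit{short} if its length is $O(h)$. A computation is \textit{bounded} if $t(1)$ and $t(m)$ are short. To \textit{trim} a word is to delete a short prefix and a short suffix. One letter changes the length of a tape by $O(1)$, so trimming the history of a bounded computation leaves it bounded.

A reduced word in $A$ is \textit{tame} if it can be trimmed to one of the following: the empty word, a word in $A_1$ or in $A_s$, or a subword of a power of a short cyclically reduced word in some $A_j$. Each argument below trims a bounded number of times, so the implied constants are uniform.

A \textit{block} of a history is a maximal subword of one phase, and a \textit{junction} is the point between two consecutive blocks. A block is \textit{interior} if it is neither first nor last. In $V$, the tape at a junction of phases $i<j$ lies in $B_i\cap B_j$. This group is $Y_i$ if $j=i+1$ and is trivial otherwise.

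\begin{lemma}\label{reflect}
Let $m$ be the history of a bounded $(\lambda,\lambda)$-reflection in $V$. Then $m$ can be trimmed into a single $A_j$ or into $A_{s-1}*A_s$. If it can be trimmed into a single $A_j$, then it is tame. The same holds for $(\mu,\mu)$-reflections with $A_1*A_2$ in place of $A_{s-1}*A_s$.
\end{lemma}

\begin{proof}
The two cases are exchanged by reversing the order of the phases, so consider the first. The tapes are nontrivial, so every junction joins consecutive phases.

Suppose a block $u_j$ with $j<s$ meets a block of phase $j-1$. The tape at this junction is a nontrivial element of $Y_{j-1}$. The tape at the other end of $u_j$ is its conjugate by $(u^{(j)})^{\pm1}$. This conjugate has length greater than $2|u|$ and lies in no $Y_i$. So the block is first or last, and it is short. After such blocks are deleted, every remaining junction joins phases $s-1$ and $s$. This proves the first assertion.

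Now let the trimmed history be $u_j$ with $j$ middle. Then $u^{(j)}$ conjugates a nontrivial short element $t$ of the free group $B$ to a short element. The axes of both elements pass within $O(h)$ of $1$. So, apart from short ends, the geodesic $[1,u^{(j)}]$ runs along the axis of $t$, whose label is periodic with short period. Hence $m$ is tame.
\end{proof}

\begin{lemma}\label{guards}
Consider a bounded computation with history $m$ in a guard.
\begin{enumerate}[label=(\alph*)]
\item If it is a reflection, then $m$ has no extreme letters.
\item If it is a reflection or is straight, and $m$ lies in $A_1*A_2$ or in $A_{s-1}*A_s$, then $m$ can be trimmed into a single $A_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $B_1=B_s=1$, we have (a), and so (b) for reflections. In the straight case of (b), the tape is trivial at every junction. By \eqref{guard}, a block $u_2$ or $u_{s-1}$ with trivial tape at one end has tape $\iota(u)^{\pm1}$ at the other. This tape is nontrivial, and $|u|=O(|\iota(u)|)$ by (E1). So a middle block that meets a junction is first or last, and it is short.
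\end{proof}

In a $(\lambda,\mu)$-computation of $V$, a block $u_j$ changes the tape $t$ to
\begin{equation}\label{step}
t'=(u^{(j)})^{-1}\,t\,u^{(j-1)}.
\end{equation}
Projecting to $Y_j$ or $Y_{j-1}$ gives $|u|\leq|t|+|t'|$. If $j$ is middle and $t,t'\in Y_{j-1}\cup Y_j$, then projecting to $Y_{j-1}\times Y_j$ shows that
\begin{equation}\label{middle}
(t,t')=\big((u^{(j-1)})^{-1},(u^{(j)})^{-1}\big)\qquad\text{or}\qquad(t,t')=\big(u^{(j)},u^{(j-1)}\big).
\end{equation}
In particular, the two neighbors of an interior block of middle phase $j$ have phases $j-1$ and $j+1$, in some order.

\begin{lemma}\label{straight}
Let $m$ be the history of a bounded $(\lambda,\mu)$-computation in $V$, and suppose $m$ is not short. Then $m$ has an extreme letter. Moreover, there are a prefix $p$ and an element $t$ of some $Y_j$ such that every $(\lambda,\mu)$-computation in $V$ with history $m$ has $t(p)=t$.
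\end{lemma}

\begin{proof}
At a junction of two extreme blocks, the tape is trivial. At a junction of an extreme block and an interior middle block, the tape is determined by $m$ through \eqref{middle}. So it suffices to show that $m$ is short if it has no junction of these two kinds.

In that case, either $m$ has at most three blocks, or all its blocks are middle and their phases are monotone. So $m$ has at most $s$ blocks. Suppose the first or last block has middle phase $j$ and meets a junction. Project \eqref{step} to a factor $Y_{j-1}$ or $Y_j$ in which the tape at that junction has trivial image. This shows that the block is short, and hence so is the tape at the junction.

Every junction either meets such a block or is connected to one through interior middle blocks. By \eqref{middle}, all junction tapes are therefore short. Since $|u|\leq|t|+|t'|$ in \eqref{step}, all blocks are short.
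\end{proof}

\begin{lemma}\label{near}
If $v=\lambda(a)^{-1}\mu(a')$ in $V$, then $|c^{-1}a|=O(|v|)$ for some $c\in\Sigma$. In particular, $\lambda(A)\cap\mu(A)=\lambda(\Sigma)$ in $V$.
\end{lemma}

\begin{proof}
We may assume that $a=mb'$ with $|b'|=|v|$ and $m\neq1$. Lemma \ref{cell} with $x=b=1$ and $x'=v$ gives a $(\lambda,\mu)$-computation with history $m$, $t(1)=1$, and $|t(m)|=O(|v|)$.

Call a prefix $p$ \textit{good} if, for some $u\in F$ and $1\leq j<s$,
$$t(p)=(u^{(j)})^{-1}\qquad\text{and}\qquad p\in\Sigma u_1\cdots u_j=\Sigma(u_{j+1}\cdots u_s)^{-1}.$$
For $u=1$, this condition does not depend on $j$. The empty prefix is good. A block $w_1$ preserves goodness, replacing $u$ with $uw$. A block $w_s$ preserves it, replacing $u$ with $w^{-1}u$. A middle block that ends at a junction preserves it by \eqref{middle}.

So either $m$ is good, in which case $|u|=|t(m)|$, or $m=pw_i$ with $p$ good and $i$ middle. In the second case, the two projections of \eqref{step} give $|u|,|w|\leq2|t(m)|$. Either way, $m$ lies within $O(|t(m)|)$ of $\Sigma$. The last assertion follows by taking $v=1$ and using \eqref{sweep}.
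\end{proof}

\section{The ambient group}

\subsection{The groups $K$, $K'$, $L$, and $H$} \

In a \textit{chain} of sectors, the side $\mu(A)$ of each sector is amalgamated with the side $\lambda(A)$ of the next. Let
$$K=V_1*_AV_2*_AV_3*_AV_4*_AV_5,\qquad K'=S*_A\bar K*_AS_0,$$
where the $V_i$ are copies of $V$ and $\bar K$ is a copy of $K$. The sides of the sectors are called \textit{spokes}. The two outermost spokes of a chain are its \textit{ends}, denoted $A^-$ (the first $\lambda$-side) and $A^+$ (the last $\mu$-side).

The maps $\rho$ combine to a retraction of a chain onto any of its spokes, so spokes are undistorted. By \eqref{sweep}, all spokes of a chain contain the same copy of $\Sigma$.

Let $L=\gen{A^-,A^+}\leq K$. Let $\gamma$ be the path of four edges from $o=V_1$ to $V_5$ in the tree of $K$. Every $l\in L$ can be written as $l=a_0a_1\cdots a_r$ with $r$ even, where $a_i\in A^-$ for even $i$, $a_i\in A^+$ for odd $i$, and $a_1,\dots,a_{r-1}\notin\Sigma$. Put $g_i=a_0\cdots a_{i-1}$. By Lemma \ref{near}, the path
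\begin{equation}\label{path}
g_1\gamma,\quad g_2\gamma^{-1},\quad g_3\gamma,\quad\dots,\quad g_r\gamma^{-1}
\end{equation}
has no backtracking. So it is the geodesic $[o,lo]$, and it follows that $L=A^-*_\Sigma A^+$.

Hence there is a homomorphism $L\to K'$ taking the ends of $K$ to the corresponding ends of $K'$. Collapsing both guards by $\rho$ gives a homomorphism $\pi:K'\to K$ whose composition with $L\to K'$ is the inclusion. So $L$ embeds in $K'$. Define
$$H=K*_LK'.$$
The map $\pi$ extends to a retraction of $H$ onto $K$.

The group $H$ is obtained by identifying the spokes of twelve sectors arranged in a circle. Let $\cP$ be the finite presentation on the generators of these sectors with the following relations: the commutation relations between generators, the definitions of the elements $\lambda(\theta)$ and $\mu(\theta)$, the identifications of spokes, and $R_0$.

\begin{lemma}\label{presentation}
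$\cP$ is a presentation of $H$, and all sectors are filled.
\end{lemma}

\begin{proof}
Only the relations \eqref{family} of $\Gamma$ are missing from $\cP$. In each of the eleven sectors other than $S$, the relation \eqref{sweep} has area $O((1+|u|)^2)$. Going around the circle yields \eqref{sweep} in $S$, and hence \eqref{family}, with area $O((1+|u|)^2)$. So $\cP$ presents $H$, and $\Gamma$ is filled by (E3).

The groups $V$ and $S_0$ are right-angled Artin groups, so they satisfy a quadratic isoperimetric inequality. Finally, $S=A_1*\big((A_2*\dots*A_{s-1})\times\Gamma\big)*A_s$, and free and direct products of filled groups with free groups are filled.
\end{proof}

\subsection{Ladders in chains} \

\begin{lemma}\label{thin}
Suppose $x^{-1}\alpha(l)x'=\beta(l')$ in a sector, where $|x|,|x'|\leq h$, $|l|\leq n$, and $l$ is tame. Then this relation has area $O(nh)+f^*(h)$.
\end{lemma}

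\begin{proof}
We may assume that $l$ is not short. Trim $l$ to a word $m\in A_j$ as in the definition of tameness, and take the computation given by Lemma \ref{cell}.

It suffices to represent the tapes $t(p)$ by short words $t_p$ in the generators of $B_j$ such that $t_{p\theta}$ is freely equal to $\hat\alpha(\theta)^{-1}t_p\hat\beta(\theta)$. Indeed, each letter of $m$ then contributes a band of area $O(h)$. Two relations of length $O(h)$ remain at the ends, and they have area $f^*(h)$.

In $V$, use reduced words. As $p$ grows, the points $\hat\alpha(p)$ and $t(1)\hat\beta(p)$ move along geodesics of the tree of $B$ at constant speed $0$ or $1$. Their distance $|t(p)|$ is a convex function, so it is $O(h)$ throughout.

In a guard with $j$ extreme, all tapes are trivial. So consider a guard with $j$ middle. We may assume $m=z^e$ with $z$ short. Write $\hat\alpha=g\varphi g^{-1}$ and $\hat\beta=g'\varphi'g'^{-1}$ on $A_j$, where $\varphi,\varphi'$ take values in $E$ and $g,g'$ are fixed words. Put $y=g^{-1}t(1)g'$. Then
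$$g^{-1}t(p)g'=\varphi(p)^{-1}y\,\varphi'(p),$$
and this element is short for $p=1$ and $p=m$. Choose a short word for $y$, taking it in the basis of $E$ if $y\in E$, as (E1) permits. Let $t_p$ be the free reduction of $g\varphi(p)^{-1}y\varphi'(p)g'^{-1}$.

If $y\notin E$, then (E2) and (E1) show that $\varphi(z)^e$ and $\varphi'(z)^e$ are short in $E$. In a free group, $|v^i|\leq|v^e|$ for $0\leq i\leq e$. So all $\varphi(p)$ and $\varphi'(p)$ are short, and so are the words $t_p$.

If $y\in E$, then the sequences $\varphi(z)^i$ and $y\varphi'(z)^i$ stay within $O(h)$ of geodesics of constant speed in the tree of $E$. They are $O(h)$ apart at $i=0$ and $i=e$ by (E1). Convexity again shows that all $t_p$ are short.
\end{proof}

In a ladder of $K$ or $K'$, every cell has the form $x_i^{-1}\alpha_i(l_{i-1})x_i'=\beta_i(l_i)$ with $l_i\in A$. Let $h$ be the size of the ladder. Write $l_0=bmb'$ with $|b|=|b'|=h$. (If $|l_0|\leq2h$, then all rungs are short.) Applying $\rho$ gives reduced factorizations
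$$l_i=b_i\,m\,b_i',\qquad b_i=\rho(x_1\cdots x_i)^{-1}b,\qquad b_i'=b'\rho(x_1'\cdots x_i'),$$
with $|b_{i-1}|\geq|x_i|$ and $|b_{i-1}'|\geq|x_i'|$. By Lemma \ref{cell}, every cell carries a bounded computation with the same history $m$, namely
\begin{equation}\label{tapes}
t_i(p)=\alpha_i(b_{i-1}p)^{-1}\,x_i\,\beta_i(b_ip).
\end{equation}
It is straight or a reflection according as the cell is. Note also that if one rung is tame, then all rungs are.

\begin{lemma}\label{chains}
Consider a ladder in $K$ or $K'$ of size at most $h$, with rungs of length at most $n$. If it has at least $16$ cells or has a tame rung, then its area is $O(nh)+f^*(h)$. Consequently, $K$ and $K'$ are filled.
\end{lemma}

\begin{proof}
We first show that a ladder with at least $16$ cells has tame rungs. At most seven consecutive cells can be straight, so the ladder has two reflections with only straight cells between them. One is a $(\lambda,\lambda)$-reflection, the other is a $(\mu,\mu)$-reflection, and they lie in different sectors.

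If both sectors are copies of $V$, then Lemma \ref{reflect} shows that $m$ can be trimmed into a single $A_j$, and so $m$ is tame. If exactly one is a guard, the same follows from Lemmas \ref{reflect} and \ref{guards}(a). If both are guards, then $m$ has no extreme letters and there is a straight $V$-cell between them. In this case, $m$ is short by Lemma \ref{straight}.

Now cut a ladder with at least $16$ cells into subladders of between $16$ and $31$ cells, of sizes $h_i$. By Lemma \ref{thin}, the $i$-th has area $O(nh_i)+f^*(h_i)$. Summing gives the claimed bound. If the ladder has fewer than $16$ cells and a tame rung, apply Lemma \ref{thin} to each cell.

Any ladder with fewer than $16$ cells has area $f^*(n+h)$, as the sectors are filled. So Lemma \ref{criterion} applies.
\end{proof}

\subsection{The subgroup $L$} \

Lemma \ref{near} has the following two consequences for the tree of $K$.

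\begin{enumerate}[label=(\roman*)]
\item If $g\gamma$ and $g'\gamma$ share two consecutive edges, then $g^{-1}g'\in\Sigma$.
\item Suppose a normal form $x_0\cdots x_q$ passes through two consecutive edges of $g\gamma$, and $x_i$ is its factor at their common vertex. Then some point of $g\Sigma$ is within $O(|x_i|)$ of $x_0\cdots x_{i-1}$.
\end{enumerate}

For (ii), note that the prefixes before and after $x_i$ are $g\lambda(a)$ and $g\mu(a')$, in some order, for some $a,a'\in A$.

\begin{lemma}\label{undistorted}
$L$ is undistorted in $K$, and hence in $K'$ and in $H$.
\end{lemma}

\begin{proof}
Let $l\in L$, and take a normal form of $l$ of size $O(1+|l|_K)$. It follows the path \eqref{path}. Apply (ii) at the middle vertex of each $g_i\gamma$ to obtain points $z_i\in g_i\Sigma$. Put $z_0=1$ and $z_{r+1}=l$.

Each $z_i^{-1}z_{i+1}$ lies in $\Sigma a_i\Sigma$, and so in $A^-$ or $A^+$. The sum of their lengths in $K$ is $O(1+|l|_K)$. As spokes are undistorted, $|l|_L=O(1+|l|_K)$. The retraction $\pi$ gives the other two statements.
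\end{proof}

\begin{lemma}\label{syllable}
Suppose $x^{-1}lx'=l'$ with $l,l'\in L$, $x\in K\setminus L$, and $x'\in K$. Let $h=1+|x|+|x'|$. Then $l=bmb'$ with $m\in A^-\cup A^+$ and $b,b'$ short elements of $L$. The same holds for $l'$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $l$. The geodesic $[o,lo]$ is a concatenation $I_1I_2I_3$ of possibly empty segments with $I_1\subset[o,xo]$, $I_2\subset x[o,l'o]$, and $I_3\subset l[o,x'o]$.

Suppose two consecutive edges of some $g_i\gamma$ lie in $I_2$. They have different types, whereas the path \eqref{path} for $l'$ passes from one translate of $\gamma$ to the next through two edges of the same type. So both edges lie in $xg'\gamma$ for a single $g'\in L$. Then (i) gives $x\in L$, a contradiction. Since $\gamma$ has four edges, each $g_i\gamma$ has two consecutive edges in $I_1$ or two consecutive edges in $I_3$.

Let $i$ be the largest index of the first kind, or $0$ if there is none. If $i>0$, apply (ii) to a normal form of $x$ of size $O(h)$. This gives a short element $b\in g_i\Sigma$. If $i=0$, put $b=1$. If $i<r$, apply (ii) to a normal form of $x'$ translated by $l$. This gives $z\in g_{i+1}\Sigma$ with $z^{-1}l$ short. If $i=r$, put $z=l$.

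Then $m=b^{-1}z\in\Sigma a_i\Sigma$. The elements $b$ and $b'=z^{-1}l$ are short in $L$ by Lemma \ref{undistorted}.
\end{proof}

A relation $x^{-1}mx'=m'$ in $K$ or $K'$ is called a \textit{passage} if $m,m'\in A^-\cup A^+$, $x\notin L$, and $x,x'$ are short. Attach the two ends to the chain as additional vertex groups, which gives leaves of the tree. By Lemma \ref{normal}, normal forms of $x$ and $x'$ between the leaves determined by $m$ and $m'$ form a ladder of size $O(h)$. Here the factors at the leaves are absorbed into their neighbors. The outer rungs of this ladder are $m$ and $m'$, and it has at least one cell since $x\notin L$.

\begin{lemma}\label{tame}
If $m$ is an outer rung of both a passage in $K$ and a passage in $K'$, then $m$ is tame.
\end{lemma}

\begin{proof}
Inverting the passages if necessary, assume that $m$ is the first rung of both ladders. Suppose the ladder in $K$ has a reflection. By Lemma \ref{reflect}, $m$ can be trimmed into a single $A_j$, into $A_1*A_2$, or into $A_{s-1}*A_s$. The first cell of the ladder in $K'$ lies in a guard. So by Lemma \ref{guards}(b), $m$ can be trimmed into a single $A_j$. By Lemma \ref{reflect}, it is tame.

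Otherwise, the ladder in $K$ consists of five straight cells. Say they run from $A^-$ to $A^+$; the other case is symmetric. Suppose $m$ is not short. By Lemma \ref{straight}, there is a prefix $p$ of the common history at which all five tapes are copies of one element $(u^{(j)})^{-1}$. By \eqref{step}, this element equals $\lambda(a)^{-1}\mu(a)$ for $a=u_1\cdots u_j$. So the product $t_1(p)\cdots t_5(p)$ telescopes to an element of $A^-A^+\subset L$. By \eqref{tapes}, the same product telescopes to an element of $A^-xA^+$. This contradicts $x\notin L$.
\end{proof}

\subsection{Proof of Theorem \ref{pattern}} \

We apply Lemma \ref{criterion} to $H=K*_LK'$. By Lemmas \ref{chains} and \ref{undistorted}, it remains to consider a ladder whose size and rung lengths are at most $n$. Its cells are reflections and lie alternately in $K$ and $K'$. A bounded number of cells have area $f^*(n)$. So we may assume that there are at least three cells and that the first and last lie in $K$.

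Each rung $l_i$ then belongs to exactly one $K$-cell. Use that cell and Lemma \ref{syllable} to write $l_i=b_im_ib_i'$, and represent the rung by this word. For the two outer rungs, this change costs $f^*(n)$.

Let $h_i$ be the total size of the cells numbered $i-2,\dots,i+2$. Absorbing the words $b$ and $b'$ into its sides, the $i$-th cell becomes a passage between $m_{i-1}$ and $m_i$ with parameter $h_i$. One of these two rungs is shared with an adjacent cell, which is a passage in the other chain with the same parameter. That rung is tame by Lemma \ref{tame}.

Replacing the sides of the passage with normal forms costs $f^*(h_i)$. By Lemma \ref{chains}, the $i$-th cell therefore has area $O(nh_i)+f^*(h_i)$. Since $\sum h_i\leq5n$, the ladder has area $f^*(n)$. Hence $\delta_H\preccurlyeq f$.

The group $\Gamma$ is a retract of $S$. By Lemma \ref{normal}, $S$ is undistorted in $K'$ and $K'$ is undistorted in $H$. So $\Gamma\leq H$ is a bi-Lipschitz embedding.

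Finally, let $\Gamma\to\Gamma_1$ be an epimorphism. Repeat the construction of Section 4.1 with $\Gamma_1$ as the tape group of $S$, composing the maps $\psi_j,\psi_j'$ with the epimorphism. That construction used only \eqref{sweep} in $S$, which still holds. The resulting quotient of $H$ contains $\Gamma_1$, so the embedding has CEP. \qed

\section{Proof systems and small cancellation}

\subsection{Proof systems} \

Let $G$ be generated by a finite set $X$, let $Y\supset X$ be a finite alphabet, and put $M=10^4$. A \textit{statement} is an element of $F(Y)$. A \textit{rule} is a tuple $c=(P_0;P_1,\dots,P_k)$ of statements, with \textit{conclusion} $P_0$ and \textit{premises} $P_1,\dots,P_k$. It is an \textit{axiom} if $k=0$. A \textit{proof system} is a set of rules. The \textit{derivable} statements form the smallest set that contains the conclusion of a rule whenever it contains all of its premises.

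Let $\#$ be a new letter and let $E=F(Y\cup\{\#\})$. Put
$$\gen c=\#P_0\#P_1\cdots\#P_k\in E,\qquad\|c\|=(k+1)\,|\gen c|.$$
The \textit{cost} of a derivation that ends with the rule $c$ is $\|c\|^2$ plus $M+1$ times the sum of the costs of the derivations of its premises. Let $\kappa(P)$ be the least cost of a derivation of $P$. The system is \textit{$f$-bounded for $G$} if:

\begin{enumerate}[label=(P\arabic*)]
\item no premise lies in $F(X)$, and every derivable $w\in F(X)$ is trivial in $G$;
\item $\kappa(P)=f^*(1+|P|)$ for every derivable $P\notin F(X)$;
\item every word of length $n$ that is trivial in $G$ is a product of conjugates of elements $w_i^{\pm1}$, where the $w_i\in F(X)$ are derivable and $\sum\kappa(w_i)=f^*(n)$.
\end{enumerate}

\subsection{The group of a proof system} \

Introduce \textit{markers} $a_{j,i}$ for $0\leq i,j\leq M$. For $v\in E$, put $[v]_j=a_{j,0}\,v\,a_{j,1}\,v\cdots v\,a_{j,M}$. For a statement $P$ and a rule $c$ with $k$ premises, put
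$$x_P=[\#P]_0,\qquad t_{c,j}=\big([\gen c]_j\big)^{k+1}\quad(1\leq j\leq M).$$
Let $\Gamma$ be generated by the markers, the basis of $E$, and a separate copy $\bar X$ of $X$, subject to the following relations:

\begin{enumerate}[label=(R\arabic*)]
\item $x_a=\bar a$ for $a\in X$, and $x_vx_w=x_{vw}$ for $v,w\in F(X)$;
\item $x_{P_0}Z\,t_{c,1}Z\,t_{c,2}Z\cdots t_{c,M}Z=t_{c,1}t_{c,2}\cdots t_{c,M}$ for each rule $c$, where $Z=x_{P_1}\cdots x_{P_k}$.
\end{enumerate}

The \textit{mass} of a relation of $\Gamma$ is the least value of $\sum|r_i|^2$ over its expressions as a product of conjugates of defining relators $r_i^{\pm1}$.

\begin{theorem}\label{horn}
Suppose the proof system is $f$-bounded for $G$. Then $X\to\bar X$ induces an isometric CEP-embedding of $G$ into $\Gamma$. The group $E$ embeds in $\Gamma$ and satisfies (E1) and (E2). Every relation of length $n$ in $\Gamma$ has mass $f^*(n)$.
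\end{theorem}

The proof occupies the rest of this section. We begin with three families of relations.

\begin{lemma}\label{masses}
For $w\in F(X)$, the relation $x_w=\bar w$ holds in $\Gamma$ and has mass $O((1+|w|)^2)$. For derivable $P$, the relation $x_P=1$ holds and has mass $O(\kappa(P))$. A word of length $n$ in $\bar X$ that is trivial in $G$ is trivial in $\Gamma$ and has mass $f^*(n)$.
\end{lemma}

\begin{proof}
For the first statement, apply (R1) while repeatedly halving $w$. For the second, note that the relator (R2) has length $O(\|c\|)$, and that deleting its $M+1$ copies of $Z$ leaves $x_{P_0}=1$. The third follows from the first two and (P3).
\end{proof}

Let $\Phi$ be the free product of $G=\gen{\bar X}$, $E$, and the infinite cyclic groups generated by the individual markers. Define $v(P)\in\Phi$ to be $\bar P$ if $P\in F(X)$, to be $1$ if $P$ is derivable, and to be $x_P$ otherwise. By (P1), the first two cases agree where they overlap. Consider the following \textit{reduced relators}:

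\begin{enumerate}[label=(\Roman*)]
\item $x_P\,v(P)^{-1}$, for each $P$ that lies in $F(X)$ or is derivable;
\item $v(P_0)Z'\,t_{c,1}Z'\cdots t_{c,M}Z'\,t_{c,M}^{-1}\cdots t_{c,1}^{-1}$, for each rule $c$ with an underivable premise, where $Z'=v(P_1)\cdots v(P_k)$.
\end{enumerate}

By Lemma \ref{masses}, $\Gamma$ is a quotient of $\Phi$ in which these relators hold. Conversely, they imply (R1) and (R2), since a rule whose premises are all derivable has a derivable conclusion. So $\Gamma$ is the quotient of $\Phi$ by the reduced relators. After trivial factors are omitted, each reduced relator is a cyclically reduced normal form in $\Phi$. Let $\ell(r)$ denote the number of syllables of $r$.

\begin{lemma}\label{small}
The symmetrized set generated by the reduced relators satisfies the condition $C'(10^{-3})$ over $\Phi$.
\end{lemma}

\begin{proof}
All syllables of a piece, except possibly its first and last, are whole syllables of both relators that contain it.

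Let $r$ have type (I). A triple $a_{0,i}(\#P)a_{0,i+1}$ or its inverse determines $P$ and its own position in $x_P^{\pm1}$. The word $x_P$ occurs in no other reduced relator. So the inner syllables of a piece include no such triple. Hence the piece has at most $7$ syllables, while $\ell(r)\geq2M+1$.

Let $r$ have type (II), and put $\ell_0=(k+1)(2M+1)$. Each $t_{c,j}$ has $\ell_0$ syllables. Each gap between consecutive factors $t_{c,j}^{\pm1}$ of the cyclic word $r$ has at most $\ell_0$ syllables. So
\begin{equation}\label{syllables}
2M\ell_0\leq\ell(r)\leq(3M+1)\ell_0.
\end{equation}
The word $t_{c,j}$ determines $c$ and $j$. It occurs once in $r$, where it is followed by $a_{0,0}$. It occurs once in $r^{-1}$, where it is not. So the inner syllables of a piece cannot include a factor $t_{c,j}^{\pm1}$ together with both adjacent syllables. Hence the piece has at most $3\ell_0+2$ syllables.
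\end{proof}

Greendlinger's lemma for free products (Theorem V.9.3 of [11]) states the following. Under $C'(\epsilon)$ with $\epsilon\leq1/6$, the normal form of a nontrivial element of the normal closure of the relators contains a subword of a symmetrized relator $r$ with more than $(1-3\epsilon)\ell(r)$ syllables.

Define the length of an element of $\Phi$ as the sum of the word lengths of its syllables. Put $b(r)=|\#P|$ in type (I) and $b(r)=|\gen c|$ in type (II). Every syllable of $r$ has length at most $b(r)$. By \eqref{syllables} and the definition of $x_P$, at least a quarter of the syllables lie in $E$ and have length exactly $b(r)$. So Greendlinger's lemma and Lemma \ref{small} give the following statement.

\begin{lemma}\label{shell}
Let $w\in\Phi\setminus\{1\}$ be trivial in $\Gamma$. Then there is a cyclic permutation $qq'$ of some $r^{\pm1}$, with $r$ a reduced relator, such that $q$ is a string of whole syllables of $w$. Moreover, the $E$-syllables of $q$ have total length at least $\ell(r)b(r)/5$, and $|q'|\leq\ell(r)b(r)/200$. These inequalities remain true if up to two end syllables are moved from $q$ to $q'$.
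\end{lemma}

\subsection{Proof of Theorem \ref{horn}} \

Call $g\in\Phi$ \textit{geodesic} if it is a shortest representative of its image in $\Gamma$. A geodesic cannot contain a word $q$ as in Lemma \ref{shell}, even one with two end syllables removed.

\textbf{1.} Let $v$ lie in $G$ or in $E$, and let $g$ be a geodesic equal to $v$ in $\Gamma$. All syllables of $v^{-1}g$ but the first are syllables of $g$. So Lemma \ref{shell} forces $v^{-1}g=1$ in $\Phi$. Hence $G$ and $E$ embed isometrically, which includes (E1).

This argument used only (P1), which remains true when $G$ is replaced with a quotient $G_1$. So $G_1$ embeds in the corresponding quotient of $\Gamma$. This proves CEP.

\textbf{2.} Suppose $gvg'=v'$ in $\Gamma$, with $v,v'\in E$ and $g\notin E$. Then $g'\notin E$. Take $g$ and $g'$ geodesic, and move any $E$-syllables at their ends into $v$ and $v'$. This changes $|v|$ by at most $|g|+|g'|$, so we may assume that $v$ is still nontrivial.

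Then $gvg'v'^{-1}$ is a normal form as written. The word $q$ given by Lemma \ref{shell}, with $v'^{-1}$ removed if it occurs, lies neither in $g$ nor in $g'$. So it contains $v$, and $|v|\leq b(r)$. The other syllables of $q$ give $|g|+|g'|\geq\ell(r)b(r)/5-2b(r)\geq b(r)$. This proves (E2).

\textbf{3.} Let $w$ be a nonempty freely reduced word that is trivial in $\Gamma$. By superadditivity, it suffices to shorten $w$ by some $d\geq1$ using a relation of mass $f^*(d)$.

If a nonempty subword in $\bar X$ is trivial in $G$, delete it and use Lemma \ref{masses}. Otherwise, $w$ spells a nontrivial normal form in $\Phi$. Replace the subword that spells $q$ with a shortest word for $q'^{-1}$. The word $q$ has at most one $G$-syllable; let $e\geq0$ be the length of its spelling in $w$. Then the length of $w$ drops by $d\geq\ell(r)b(r)/6+e$.

Respelling that syllable has mass $f^*(e+b(r))$. A relator $r$ of type (I) has mass $f^*(b(r))$ by Lemma \ref{masses} and (P2). A relator of type (II) is obtained from one relator (R2), of length $O(\ell(r)b(r))$, by replacing words $x_{P_i}$ with $v(P_i)$. There are at most $M+1$ replacements for each $i$, and $\sum|\#P_i|=b(r)$, so they have total mass $f^*(b(r))$. Hence the whole step has mass $f^*(d)$. \qed

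\section{Proof of Theorems \ref{main} and \ref{mass}}

We use the following standard fact. If $k>1$, $a<k^2$, and $g(n)\leq O(n^2)+a\,g(n/k+O(1))$ for all large $n$, with $g$ nondecreasing, then $g(n)=O(n^2)$.

\subsection{Schemes} \

A \textit{scheme} is a family of rules whose statements are fixed products of letters and of homomorphic images of finitely many variables. Each variable ranges over the free group on a subset of $Y$. We require every variable to occur as a subword of one of the statements, without cancellation.

If a proof system consists of finitely many schemes, then (R1) and (R2) form a pattern presentation. For a given scheme, $F$ is the free product of the ranges of the variables, and $u$ is the product of their values. So each relator $r$ has weight $O(|r|^2)$. Bi-Lipschitz CEP-embeddings compose, so Theorems \ref{pattern} and \ref{horn} give:

\begin{lemma}\label{schemes}
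If $G$ has an $f$-bounded proof system consisting of finitely many schemes, then $G$ is $f$-embeddable.
\end{lemma}

\subsection{The schemes of a Turing machine} \

Let $R$ and $\tau$ be as in Theorem \ref{mass}. Replace each tape of the machine with two stacks, writing the top of a stack on the left and using a bottom marker $\bot$. A \textit{move} $(q,\mathbf a)\to(q',\mathbf b)$ changes the state from $q$ to $q'$ and replaces the prefixes $\mathbf a$ of the stacks with $\mathbf b$. Here $\mathbf a$ and $\mathbf b$ are tuples whose entries are letters or empty words.

Add a \textit{clock} stack, from which every move removes one letter $e$ and to which no move adds anything. A word $r\in R$ is then accepted in $O(\tau(r))$ moves, provided the clock is long enough. No word outside $R$ is ever accepted.

Let $D$ be the stack alphabet. It is disjoint from $X$ and contains a copy $\tilde X$ of $X\cup X^{-1}$. Let $\varphi:F(\tilde X)\to F(X)$ be the natural homomorphism. The alphabet $Y$ consists of $X$, $D$, a separator, and letters $\Eq$, $\Pos$, and $\Run_{q,q'}$. An expression such as $\Eq(u,v)$ denotes the letter $\Eq$ followed by its arguments, with separators between them.

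Put $k=2(M+1)$. Variables range over $F(D)$ unless stated otherwise. Bold letters are tuples with one entry for each stack, and they are multiplied entrywise. The schemes are as follows.

\begin{enumerate}[label=(S\arabic*)]
\item Axioms $\Eq(u,u)$, $\Pos(1)$, and $\Pos(y)$ for $y\in D$.
\item From $\Pos(u_1),\dots,\Pos(u_k)$, derive $\Pos(u_1\cdots u_k)$.
\item Axioms $\Run_{q,q}(\mathbf1,\mathbf1)$, and $\Run_{q,q'}(\mathbf a,\mathbf b)$ for each move $(q,\mathbf a)\to(q',\mathbf b)$.
\item Derive $\Run_{q_0,q_k}(\mathbf u_1\mathbf w_1,\mathbf v_k\mathbf w_k)$ from the following premises: $\Run_{q_{i-1},q_i}(\mathbf u_i,\mathbf v_i)$ and, entrywise, $\Pos(\mathbf w_i)$ for $1\leq i\leq k$; and, entrywise, $\Eq(\mathbf v_i\mathbf w_i,\mathbf u_{i+1}\mathbf w_{i+1})$ for $1\leq i<k$.
\item From $\Run_{q_{\rm start},q_{\rm accept}}\big((z\bot,\bot,\dots,\bot,y),\mathbf v\big)$, derive $\varphi(z)$. Here $z$ ranges over $F(\tilde X)$, and the clock $y$ ranges over $F(\{e\})$.
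\end{enumerate}

\begin{lemma}\label{run}
$\Pos(u)$ is derivable if and only if $u$ is a positive word. $\Run_{q,q'}(\mathbf u,\mathbf v)$ is derivable if and only if all entries are positive and some sequence of moves leads from $(q,\mathbf u)$ to $(q',\mathbf v)$. Every derivable $P\notin F(X)$ satisfies $\kappa(P)=O(|P|^2)$.
\end{lemma}

\begin{proof}
The ``only if'' statements follow by induction on derivations. For (S4), note that a sequence of moves remains valid when positive words are added at the bottoms of the stacks.

The axioms $\Eq(u,u)$ have quadratic cost. Cutting a positive word into $k$ nearly equal parts bounds the cost of $\Pos$ by a function satisfying $g(n)\leq O(n^2)+(M+1)k\,g(\lceil n/k\rceil)$. So this cost is quadratic too.

Call a sequence of moves \textit{tight} if it removes every letter of its initial stacks. If it has $t$ moves, then its initial and final stacks have length at most $t$. Tight sequences with $t\leq1$ are axioms.

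Cut an arbitrary sequence of $t$ moves into $k$ parts of at most $\lceil t/k\rceil$ moves each. Let $\mathbf w_i$ be the portions of the stacks that the $i$-th part does not touch. Then (S4) derives the corresponding statement $P$ from $k$ statements for tight sequences and $O(1)$ statements $\Pos$ and $\Eq$ of length $O(|P|+t)$.

Let $g(t)$ be the largest value of $\kappa$ on statements for tight sequences of at most $t$ moves. Then $g$ satisfies the same recurrence as above, so $g(t)=O(t^2)$. In general, the clock gives $t\leq|P|$. Hence $\kappa(P)=O(|P|^2)$.
\end{proof}

By Lemma \ref{run}, the derivable elements of $F(X)$ are the free reductions of the words $r\in R$, and $\kappa(r)=O(\tau(r)^2)$. So (P1) and (P2) hold, and the hypothesis of Theorem \ref{mass} gives (P3). Lemma \ref{schemes} now proves Theorem \ref{mass}, and with it Theorem \ref{main}. \qed

\subsection{General rules} \

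Applying Theorem \ref{horn} a second time removes the restriction to schemes.

\begin{theorem}\label{general}
Suppose $G$ has an $f$-bounded proof system whose set of words $\gen c$ is accepted in nondeterministic linear time. Then $G$ is $f$-embeddable.
\end{theorem}

\begin{proof}
The relators (R1) and (R2) of the associated group $\Gamma$ are accepted in nondeterministic linear time. The machine guesses and checks the rule, or the words $v,w$, writes out the relator, and compares it with the input. By Theorem \ref{horn}, this presentation satisfies the hypothesis of Theorem \ref{mass}. So $\Gamma$ is $f$-embeddable, and hence so is $G$.
\end{proof}

In the remaining sections, statements outside $F(X)$ encode finite data as positive words in $Y\setminus X$.

\section{Proof of Theorem \ref{examples}}

In both cases, we apply Theorem \ref{general} with $f(n)=n^2$. Each system has statements with an evident meaning and rules that preserve truth. True statements of bounded length are taken as axioms. It then suffices to derive every true statement at quadratic cost, using rules that can be checked in linear time.

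\subsection{The Grigorchuk group} \

This group [5] acts on the binary tree and is generated by involutions $a,b,c,d$. The element $a$ swaps the two subtrees, while $b=(a,c)$, $c=(a,d)$, and $d=(1,b)$. Reduce a word of length $n$ in $\gen a*\gen{b,c,d}\cong\mathbb Z_2*\mathbb Z_2^2$. The word is trivial if and only if it has an even number of letters $a$ and its two sections are trivial. The sections are computed in linear time and have length at most $(n+1)/2$.

Fix $j$ with $2^j>M+1$. Use statements $\mathsf{Triv}(w)$. One rule derives $\mathsf{Triv}(w)$ from the statements for the $2^j$ sections obtained by iterating this procedure $j$ times, provided all the parity tests succeed. Another rule derives $w\in F(X)$ from $\mathsf{Triv}(w)$. The cost satisfies $g(n)\leq O(n^2)+(M+1)2^jg(n/2^j+1)$, so it is quadratic.

\subsection{Linear groups} \

By restriction of scalars, assume $G\leq GL_d(\mathbb Q)$. Let $N$ be a common denominator for the entries of the generators and their inverses. Assign to each such matrix $g$ the integer matrix $\mathrm{diag}(Ng,N)$. A word of length $n$ is trivial if and only if the product of the assigned matrices is scalar. The entries of this product have $O(n)$ binary digits.

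Let $\mathsf{Mul}(a,b,c)$ assert that $ab=c$ for integers written in binary. Applying Karatsuba's identity [9] $j$ times reduces a product of $n$-digit numbers to $3^j$ products of numbers with $n/2^j+O(1)$ digits. For fixed $j$, the reduction uses a bounded number of additions, subtractions, and shifts, so it can be checked in linear time. Take it as a rule, with $j$ so large that $(M+1)3^j<4^j$. Then true statements $\mathsf{Mul}$ have quadratic cost.

Let $\mathsf{Prod}(w,Q)$ assert that the product assigned to $w$ is the matrix $Q$. Cut $w$ into $k=2(M+1)$ nearly equal parts $w_i$. Derive $\mathsf{Prod}(w,Q)$ from statements $\mathsf{Prod}(w_i,Q_i)$ and the $O(1)$ statements $\mathsf{Mul}$ needed to verify $Q=Q_1\cdots Q_k$. The cost satisfies $g(n)\leq O(n^2)+(M+1)k\,g(\lceil n/k\rceil)$, so it is quadratic. Finally, derive $w\in F(X)$ from $\mathsf{Prod}(w,Q)$ whenever $Q$ is scalar. \qed

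\section{Proof of Theorem \ref{onetape}}

\subsection{From machines to groups} \

We subdivide a run along short crossing sequences, as in Paterson's simulation of one-tape machines [15]. We may assume that the tape is infinite only to the right, and that the machine accepts with a blank tape and with its head on the first square. This changes the time by a constant factor.

A \textit{patch} is the restriction of a run to an interval of squares and an interval of time. Its \textit{description} records the following:
\begin{itemize}
\item the contents of these squares at the beginning and at the end;
\item at both of these times, the position and state of the head if it is inside the patch, and otherwise the side on which it lies;
\item the crossing sequences, consisting of directions and states, at the two boundaries.
\end{itemize}

A description is \textit{realizable} if the machine, with the head entering as prescribed, can behave as described within these squares. Matching realizable descriptions can be concatenated in time. By the usual crossing sequence argument, they can also be placed side by side when they agree on the common boundary.

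We also allow \textit{blank} descriptions, in which the width is left unspecified. These assert that for some width there is a realization whose squares are blank, and do not contain the head, at the beginning and at the end. A description has \textit{order} $b$ if both crossing sequences, and the width when it is specified, are at most $b$.

The statements are $\Bl(b,\mathfrak d)$, where $b$ is written in unary and $\mathfrak d$ has order $b$. Fix a large constant $b_0$. For $b>b_0$, put
$$k=2^{\lceil\sqrt{\log b}\,\rceil},\qquad b'=\lceil b/k\rceil,$$
with logarithms to base $2$. The rules are as follows.

\begin{enumerate}[label=(B\arabic*)]
\item For $b\leq b_0$, the finitely many statements with realizable $\mathfrak d$ are axioms.
\item For $b>b_0$, derive $\Bl(b,\mathfrak d)$ from at most $20k^2$ statements $\Bl(b',\mathfrak d_i)$ that fit together to give $\mathfrak d$. The premises are listed in columns. Each column is a concatenation in time, and adjacent columns agree on their common boundary. A blank description may occur only as a whole column, and only if $\mathfrak d$ is blank.
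\item Derive the free reduction of $w$ from $\Bl(b,\mathfrak d)$ and $\Bl(b,\mathfrak d')$, if $\mathfrak d'$ is blank and placing it to the right of $\mathfrak d$ describes a complete accepting run on $w$.
\end{enumerate}

These rules can be checked in linear time on a multi-tape machine. Derivable descriptions are realizable, so (P1) holds.

Let $g(b)$ be the largest cost of a derivable statement $\Bl(b,\mathfrak d)$. Then $g(b)\leq k^{O(1)}b^2+20(M+1)k^2g(b')$. Since $kb'\leq2b$, this gives
$$g(b)/b^2\leq k^{O(1)}+O(1)\cdot g(b')/b'^2.$$
For $b>b_0$, we have $\sqrt{\log b'}\leq\sqrt{\log b}-1/3$. So the recursion has depth $O(\sqrt{\log b})$, and
\begin{equation}\label{blockcost}
g(b)\leq b^2\,2^{O(\sqrt{\log b})}.
\end{equation}

\begin{lemma}\label{patches}
If a description $\mathfrak d$ of order $b$ is realized by a patch containing at most $b^2$ steps, then $\Bl(b,\mathfrak d)$ is derivable.
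\end{lemma}

\begin{proof}
We induct on $b$, and may assume $b>b_0$. The inner boundaries of the patch are crossed at most $b^2\leq k^2b'^2$ times in total. So those in some residue class modulo $b'$ are crossed at most $k^2b'$ times. Cut along them, obtaining strips of width at most $b'$. Summed over all strips, the number of crossings at their boundaries is at most $2k^2b'+2b\leq4k^2b'$.

If $\mathfrak d$ is not blank, there are at most $k+2$ strips, and we call all of them \textit{heavy}. If $\mathfrak d$ is blank, call a strip heavy if it contains more than $b'^2$ steps or has more than $b'$ crossings. In both cases, there are at most $5k^2$ heavy strips.

Cut each heavy strip in time whenever it has accumulated $b'^2$ steps or $b'$ crossings. This gives at most $5k^2+k^2+4k^2$ patches. Merge consecutive strips that are not heavy greedily into groups of at most $b'^2$ steps. Any two adjacent groups together contain more than $b'^2$ steps, so there are at most $(5k^2+1)+2k^2$ groups. Give these groups blank descriptions.

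All the resulting descriptions have order $b'$ and are realized with at most $b'^2$ steps. So the inductive hypothesis and (B2) apply.
\end{proof}

Now let $w$ have length $n$ and be accepted in $t=O(T(n))$ steps. Put $b=2(n+\lceil\sqrt t\,\rceil)$. Some boundary between squares $n$ and $b$ is crossed at most $b$ times. Cutting there and applying Lemma \ref{patches} and (B3) gives $\kappa(w)\leq b^22^{O(\sqrt{\log b})}$, where $b^2=O(T(n))$.

Together with \eqref{blockcost}, this shows that the system is $f$-bounded for the admissible function $f(n)=T(n)2^{C\sqrt{\log T(n)}}$ when $C$ is large. Theorem \ref{general} now proves part (1).

\subsection{From groups to machines} \

Let $G\leq H$, and let $w$ be a trivial word of length $n$ in the generators of $G$. Rewrite $w$ in the generators of $H$. Take a van Kampen diagram of minimal area, attach a collar along its boundary, and triangulate its cells. The result is a disk glued from $N=O(T(Cn))$ triangles, with $O(n)$ boundary edges. Its edges are labelled from a fixed finite subset of $H$ containing $1$, and the label of each triangle is trivial in $H$.

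The machine guesses such a disk piece by piece. It stores \textit{lists} of cyclic words. Call a list \textit{valid} if some product of conjugates of its words, each used once, is trivial in $H$. The order of the factors does not matter for this property. The following operations preserve validity:

\begin{enumerate}[label=(O\arabic*)]
\item create a list consisting of one trivial word of length three;
\item given words $ew_1$ and $e^{-1}w_2$ in different lists, replace them with $w_1w_2$ and merge the lists;
\item replace a word $ew_1e^{-1}w_2$ with the two words $w_1$ and $w_2$ in the same list.
\end{enumerate}

Empty words are discarded. The machine accepts if it is left with one list, consisting of one cyclic word, that spells the rewritten input after letters $1$ are deleted. So it accepts only trivial words.

Each letter is stored in a record, along with the numbers of its list and its word, its position, and the length of its word. The machine guesses the width of the records at the start, and $O(\log N)$ digits suffice. To the right of the input, the tape holds a stack of segments, each containing whole lists. The machine may create a new last segment by (O1), join the last two segments, or apply (O2) or (O3) within the last segment.

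Each of (O2) and (O3) updates the records by arithmetic involving a bounded number of parameters. The head carries these parameters, together with a counter that supplies fresh numbers. So on a segment of $\ell$ records, an operation takes a bounded number of sweeps and time $\ell\log^{O(1)}N$. The final comparison takes time $n^2\log^{O(1)}N$.

It remains to choose a good order of assembly. The planar separator theorem [10] states that a planar graph with $p$ vertices has a set of $O(\sqrt p)$ vertices whose removal leaves two mutually nonadjacent parts of at most $2p/3$ vertices each. The dual graph of the disk is planar and has degree at most three. So any set $P$ of $p\geq2$ triangles splits into two sets of at most $2p/3$ triangles with $O(\sqrt p)$ edges between them. To assemble $P$, assemble the two sets recursively, join their segments, and glue these edges. Any gluing of a triangle to itself is performed when the triangle is created.

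At each stage, the lists correspond to the components of the surface glued so far, and their words correspond to the boundary circles. This surface is planar. So two edges to be glued never lie on different boundary circles of one component, and each gluing is an instance of (O2) or (O3).

Fix $p$, and consider the sets in the recursion whose sizes lie in $[p,3p/2)$. They are disjoint, so there are $O(N/p)$ of them. Each of their unglued edges lies on the boundary of the disk or in the separator of a larger set. Summing over the larger size classes, there are $O(n+N/\sqrt p)$ such edges in total.

Each of these sets requires $O(\sqrt p)$ operations, on a segment that holds its unglued edges and $O(\sqrt p)$ further records. So this size class takes time $(n\sqrt p+N)\log^{O(1)}N$. Summing over the $O(\log N)$ classes gives total time $(n^2+N)\log^{O(1)}N$. This proves part (2). \qed

\section{References}

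\begingroup
\parindent=0pt\parskip=3pt

[1] J.-C. Birget, A. Yu. Ol'shanskii, E. Rips, M. V. Sapir, \textit{Isoperimetric functions of groups and computational complexity of the word problem}, Ann. of Math. 156 (2002), 467--518.

[2] B. Chornomaz, F. Wagner, \textit{Quasilinear emulation of Turing machines by $S$-machines}, arXiv:2304.07603.

[3] Y. de Cornulier, R. Tessera, \textit{Metabelian groups with quadratic Dehn function and Baumslag--Solitar groups}, Confluentes Math. 2 (2010), 431--443.

[4] E. Ghys, P. de la Harpe (eds.), \textit{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser (1990).

[5] R. I. Grigorchuk, \textit{On Burnside's problem on periodic groups}, Funct. Anal. Appl. 14 (1980), 41--43.

[6] M. Gromov, \textit{Hyperbolic groups}, in Essays in Group Theory, Springer (1987), 75--263.

[7] M. Gromov, \textit{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182 (1993).

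[8] G. Higman, \textit{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.

[9] A. Karatsuba, Yu. Ofman, \textit{Multiplication of multidigit numbers on automata}, Soviet Physics Doklady 7 (1963), 595--596.

[10] R. J. Lipton, R. E. Tarjan, \textit{A separator theorem for planar graphs}, SIAM J. Appl. Math. 36 (1979), 177--189.

[11] R. C. Lyndon, P. E. Schupp, \textit{Combinatorial Group Theory}, Springer (1977).

[12] A. Yu. Ol'shanskii, \textit{Hyperbolicity of groups with subquadratic isoperimetric inequality}, Internat. J. Algebra Comput. 1 (1991), 281--289.

[13] A. Yu. Ol'shanskii, \textit{Polynomially-bounded Dehn functions of groups}, J. Comb. Algebra 2 (2018), 311--433.

[14] A. Yu. Ol'shanskii, M. V. Sapir, \textit{Length and area functions on groups and quasi-isometric Higman embeddings}, Internat. J. Algebra Comput. 11 (2001), 137--170.

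[15] M. S. Paterson, \textit{Tape bounds for time-bounded Turing machines}, J. Comput. System Sci. 6 (1972), 116--124.

[16] M. V. Sapir, J.-C. Birget, E. Rips, \textit{Isoperimetric and isodiametric functions of groups}, Ann. of Math. 156 (2002), 345--466.

[17] R. M. Smullyan, \textit{Theory of Formal Systems}, Princeton University Press (1961).

[18] F. Wagner, \textit{Torsion subgroups of groups with quadratic Dehn function}, arXiv:2010.05381.

[19] F. Wagner, \textit{Quasi-isometric Higman embeddings and the Dehn function}, arXiv:2509.17841.

\endgroup

\end{document}
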